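\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cK}{\mathcal K}
\newcommand{\triv}{\mathbf 1}
\newcommand{\wa}{w_{\mathrm{arith}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
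\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Parity of ranks of Jacobians via Lagrangian subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dokchitser, Green, Konstantinou and Morgan showed that, if Tate--Shafarevich groups are
finite, the parity of the rank of a Jacobian over a number field is a product of explicit
local signs. We give a short construction of such signs and a direct proof of the formula.
It uses one isogeny for each of finitely many primes, and needs no covers of curves, Brauer
relations or regulator constants. The signs do not involve a map to $\mathbb P^1$, and the
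formula holds for every principally polarised abelian variety.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The global root number of an abelian variety over a number field is a product of local
signs, and the Birch--Swinnerton-Dyer conjecture predicts that it gives the parity of the
Mordell--Weil rank. So this parity ought to be computable one place at a time. For
Jacobians, Dokchitser, Green, Konstantinou and Morgan \cite[Theorem 1.1]{DGKM} confirmed
this under the Shafarevich--Tate conjecture, by constructing arithmetic substitutes for the
local root numbers. The purpose of this note is to give a simpler proof of their theorem.

\begin{theorem}[=Corollary \ref{cor:jac}]\label{thm:introjac}
There are explicit signs $\wa(X/\cK)\in\{\pm1\}$, attached to smooth proper curves $X$ over
local fields $\cK$ of characteristic $0$, with the following property. Let $K$ be a number
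field over which all Jacobians have finite Tate--Shafarevich group. Then every curve $X/K$
satisfies
$$
  (-1)^{\rk \Jac_X}=\prod_{v\textup{ place of }K}\wa(X/K_v).
$$
\end{theorem}

The argument sees the curve only through its Jacobian, and proves the following more
general statement.

\begin{theorem}[=Theorem \ref{thm:main}]\label{thm:intromain}
Let $A$ be a principally polarised abelian variety of dimension $g$ over a number field
$K$. If $\Sha(A/K(A[2]))$ has finite $p$-primary part for each prime $p$ dividing
$\#\Sp_{2g}(\F_2)$, then
$$
  (-1)^{\rk A}=\prod_{v\textup{ place of }K}\wa(A/K_v).
$$
\end{theorem}

The proof in \cite{DGKM} writes $X$ as a cover of $\mathbb P^1$ and passes to the Galois
closure. It develops regulator constants and local invariants for Brauer relations acting on
curves, and combines them with an induction theorem for characters of trivial determinant
\cite{VD}. This reduces the problem to a discriminant curve, which is treated by means of a
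second Galois closure and two biquadratic covers.

We use a single kind of isogeny instead. Call an isogeny $\phi$ of principally polarised
abelian varieties a \emph{$\sqrt p$-isogeny} if $\phi^\vee\phi=[p]$. Such an isogeny
determines a parity:

\begin{theorem}[=Theorem \ref{thm:isog}]\label{thm:introisog}
If $\phi:A\to A'$ is a $\sqrt p$-isogeny over a number field $K$, then the
$p^\infty$-Selmer rank of $A$ satisfies $(-1)^{\rk_pA}=\prod_v\lambda(\phi/K_v)$, for
explicit local signs $\lambda$.
\end{theorem}

A general $A$ has no such isogeny. However, a little group theory in $\Sp_{2g}(\F_2)$
produces twists $A\otimes M_p$ of powers of $A$, each with a $\sqrt p$-isogeny $\phi_p$,
whose ranks add up to $\rk A$ modulo $2$. One then takes $\wa=\prod_p\lambda(\phi_p)$.

\begin{example}
Let $E/K$ be an elliptic curve for which $F=K(E[2])$ has Galois group $S_3$. Let $F_3$ be a
cubic subfield, and $E_\Delta$ the quadratic twist of $E$ by its discriminant. One can take
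$$
  E\otimes M_2=\Res_{F_3/K}E\times\Res_{F/K}E,\qquad
  E\otimes M_3=\Res_{F_3/K}E\times E_\Delta .
$$
The first has a $\sqrt2$-isogeny because $E$ has a point of order $2$ over $F_3$ and over
$F$. The second has a $\sqrt3$-isogeny with kernel $E[3]\otimes C$, where
$C\subset\F_3^4$ is the tetracode (Lemma \ref{lem:code} with $p=3$). If $\tau$ is the
irreducible character of $S_3$ of degree $2$, the characters of $M_2$ and $M_3$ add up to
$\triv+2(\triv+\sgn+2\tau)$. So the two ranks add up to $\rk E$ modulo $2$.
\end{example}

\begin{remark}
Constructing the signs is part of proving Theorem \ref{thm:introjac}, and neither
construction is canonical. The signs of \cite{DGKM} depend on a map $X\to\mathbb P^1$ and
on a choice of Brauer relations in each symmetric group. Ours depend on one choice of
lattices $M_p$ for each $g$. We do not claim that the two agree place by place. For a given
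curve, each proof needs only finitely many primary parts of Tate--Shafarevich groups to be
finite, but the lists differ: \cite[\S7.3]{DGKM} uses the two Galois closures, and we use
$\Jac_X$ over its $2$-torsion field. The results of \cite{DGKM} on $L$-functions and root
numbers are not treated here.
\end{remark}

\begin{remark}
The method has the following sources.
\begin{enumerate}
\item Reading off parities from isogenies goes back to Cassels' formula \cite{Cas}. For odd
$p$, Theorem \ref{thm:introisog} is known; see Coates--Fukaya--Kato--Sujatha \cite{CFKS}
and Dokchitser--Dokchitser \cite[\S4]{DD10}. For $p=2$, Dokchitser and Maistret
\cite[Theorem 3.2]{DM} give a local formula when both $A$ and $A'$ are Jacobians.
\item Descending from the subfields of $K(A[2])$ fixed by $2$-groups is an idea of T.~and
V.~Dokchitser; see \cite{DD09} and \cite[Appendix B]{DM}, where it is carried out with
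regulator constants. Theorem \ref{thm:lattices} is a version of that reduction. In it, a
classical self-dual code replaces the dihedral parity formulae of Mazur--Rubin \cite{MR}
and \cite{DD10}.
\item What has limited this route in higher dimension is that $\#\Sha$ may be twice a
square. Poonen and Stoll \cite{PS} give a local criterion for this for Jacobians, but the
auxiliary abelian varieties need not be Jacobians (compare Docking \cite[\S3]{Doc}). The
new step here is that the \emph{change} in $\#\Sha$ modulo squares under a
$\sqrt2$-isogeny is always local (Proposition \ref{prop:sha}). It is modelled on Morgan's
theorem for quadratic twists \cite[Theorem 1.4]{Mor}, which also rests on a universal
cochain on a symplectic group.
\end{enumerate}
For recent work on root numbers in genus $2$ see Gehrunger \cite{Geh}, who also reports a
recent proof of the finiteness of $\Sha$. We do not use that result.
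\end{remark}

\subsection{Overview of the paper}
The lattices $M_p$ are constructed in \S\ref{sec:lattices}, which is pure group theory.
Theorem \ref{thm:introisog} is proved in \S\ref{sec:isog}, independently of
\S\ref{sec:lattices}. In \S\ref{sec:main} we define $\wa$ and deduce Theorems
\ref{thm:intromain} and \ref{thm:introjac}.

\subsection{Notation}
All fields have characteristic $0$. The letter $K$ denotes a number field, $\cK$ a local
field (possibly archimedean) and $L$ an arbitrary field. Abelian varieties are principally
polarised, and identified with their duals, unless we say otherwise. A \emph{Lagrangian} in
a space with a non-degenerate pairing is a subspace equal to its orthogonal complement.
Cochains are continuous, $d$ is the coboundary, and we identify $\{\pm1\}$ with $\F_2$.

\medskip
\begin{tabular}{ll}
$\rk_pA$ & $\rk A$ plus the $\Z_p$-corank of $\Sha(A)[p^\infty]$\\
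$\Sha_p(A)$ & the (finite) quotient of $\Sha(A)[p^\infty]$ by its maximal divisible subgroup\\
$z(\phi/L)$ & $\#\coker/\#\ker$ for the map $A(L)\to A'(L)$ given by an isogeny $\phi$\\
$R(H)$ & the ring of virtual characters of $\Q[H]$-modules, for a finite group $H$\\
$\triv$ & the trivial character
\end{tabular}
\medskip

We rely on the following classical facts.

\begin{theorem}\label{thm:facts}
Let $\phi:A\to A'$ be an isogeny and $p$ a prime.
\begin{enumerate}
\item The kernel of a $\sqrt p$-isogeny from $A$ is a Lagrangian in $A[p]$. Conversely, the
quotient of $A$ by a Galois-stable Lagrangian in $A[p]$ has a unique principal polarisation
making the quotient map a $\sqrt p$-isogeny.
\item Over $\cK$, the Kummer images in $H^1(\cK,\ker\phi)$ and $H^1(\cK,\ker\phi^\vee)$
are orthogonal under cup product. Over $K$, we have $z(\phi/K_v)=1$ at finite places
$v\nmid\deg\phi$ of good reduction, and
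$$
  \prod_v z(\phi/K_v)=\frac{z(\phi/K)}{z(\phi^\vee/K)}\cdot
  \frac{\#\Sha(A)[\phi]}{\#\Sha(A')[\phi^\vee]} .
$$
\item The Cassels--Tate pairing is perfect and antisymmetric on $\Sha_p(A)$, and $\phi$,
$\phi^\vee$ are adjoint for it. In particular, $\#\Sha_p(A)$ is a square for odd $p$.
\item Let $a\in\Sha(A)$ be the image of $\theta\in Z^1(K,A[2])$. Take any
$\tilde\theta\in C^1(K,A[4])$, $\epsilon\in C^2(K,\overline K^\times)$ and
$R_v\in A(\overline K_v)$ with $2\tilde\theta=\theta$,
$d\epsilon=d\tilde\theta\cup\theta$ and $d(2R_v)=\theta$ over $K_v$, the cup product being
taken for the Weil pairing on $A[2]$. Then
$$
  \langle a,a\rangle=\sum_v\inv_v\bigl((\tilde\theta-dR_v)\cup\theta-\epsilon\bigr).
$$
\item The quadratic forms $A[2]\to\F_2$ refining the Weil pairing form an $A[2]$-torsor;
call its class the \emph{theta class}. Over $\cK$, the theta class maps to $0$ in
$H^1(\cK,A)$. Over $K$, its image $a\in\Sha(A)[2]$ has $\langle a,a\rangle=0$ if and only
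if $\#\Sha_2(A)$ is a square.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) see \cite[Proposition 16.8]{MilAV}. Part (2) is Tate's local duality and the
formula of Cassels and Tate \cite[I.3 and I.(7.3.1)]{MilADT}, which does not need $\Sha$ to
be finite. For (3) see \cite[I.6]{MilADT} and \cite[Corollary 6]{PS}. Part (4) is the Weil
pairing definition of the Cassels--Tate pairing \cite[\S12]{PS}. Part (5) is
\cite[Lemma 1, Theorem 8]{PS}, together with the description of their class in
\cite[\S3.4]{PR}.
\end{proof}

\section{Lattices with Lagrangians}\label{sec:lattices}

Fix $g\ge1$. Let $V=\F_2^{2g}$ with its standard symplectic form, and let
$G=\Sp_{2g}(\F_2)$. In this section we show that, modulo $2$, the trivial character of $G$
is accounted for by lattices that will give rise to $\sqrt p$-isogenies.

\begin{definition}
For $H\le G$, an \emph{$H$-lattice} is a module $M=\Z^k$, $k\ge0$, with the dot product,
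on which $H$ acts by signed permutation matrices. A \emph{$p$-Lagrangian} for $M$ is an
$H$-stable Lagrangian in $M/pM$ if $p$ is odd, and in $V\otimes M$ if $p=2$.
\end{definition}

Having a $p$-Lagrangian is preserved by orthogonal sums. It is also preserved by induction
from a subgroup: take the sum of the translates of the given Lagrangian.

\begin{theorem}\label{thm:lattices}
There are $G$-lattices $M_p$ with $p$-Lagrangians $C_p$, indexed by the primes
$p\mid\#G$, whose characters satisfy $\sum_p\chi_{M_p}\equiv\triv \pmod{2R(G)}$.
\end{theorem}

For odd $p$ the Lagrangians come from the extended Reed--Solomon code.

\begin{lemma}\label{lem:code}
Let $p$ be odd, and let $H$ act on the set $S=\F_p$ by affine maps $x\mapsto ax+b$. Let
$\chi:H\to\{\pm1\}$ be the Legendre symbol of $a$. Then $\Z[S]\oplus\Z(\chi)$ has a
$p$-Lagrangian.
\end{lemma}

\begin{proof}
Put $m=\frac{p-1}2$. Let $C$ consist of the vectors $\bigl((f(x))_{x\in S},f_m\bigr)$, where
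$f\in\F_p[x]$ has degree at most $m$ and $f_m$ is its coefficient of $x^m$. Then
$\dim C=\frac{p+1}2$. An affine substitution multiplies $f_m$ by $a^m=\chi$, so $C$ is
$H$-stable. The sum $\sum_{x\in\F_p}x^i$ is $0$ for $0\le i<p-1$ and $-1$ for $i=p-1$.
Hence $\sum_xf(x)^2+f_m^2=0$, and $C$ is isotropic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattices}]
For $H\le G$, let $J(H)\subset R(H)$ be the subgroup generated by $2R(H)$ and the
characters of $H$-lattices that have a $p$-Lagrangian for some $p\mid\#G$. It is enough to
show that $\triv\in J(G)$, since we can then reduce the coefficients modulo $2$ and take
orthogonal sums.

We show that $\triv\in J(H)$ by induction on $\#H$. Let $I$ be the $\Z$-span of the
characters $\Ind_{H'}^H\triv$ for proper subgroups $H'<H$. By the inductive hypothesis,
$I\subset J(H)$.

\emph{Case 1: $H$ is a $2$-group.} The number of Lagrangians in $V$ is
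$\prod_{i=1}^g(2^i+1)$, which is odd, so $H$ fixes one. It is a $2$-Lagrangian for the
trivial lattice $\Z$.

\emph{Case 2: $H=Z\rtimes P$, with $Z\ne1$ cyclic of odd order and $P$ a $2$-group.}
Take a prime $p\mid\#Z$. Then $H$ acts transitively on $S=Z/Z^p\simeq\F_p$ by affine maps,
$Z$ by translation and $P$ by conjugation. The character of $\Z[S]$ lies in $I$, so
$\chi\in J(H)$ by Lemma \ref{lem:code}. Either $\chi=\triv$, or
$\triv+\chi=\Ind_{\ker\chi}^H\triv\in I$. In both cases $\triv\in J(H)$.

\emph{Case 3: all other $H$.} Here we repeat the usual proof of Solomon's induction theorem
\cite[Chapter 8]{Isa}. For $h\in H$, let $Z$ be the odd part of $\langle h\rangle$ and $N$
its normaliser in $H$. Let $H_h/Z$ be a Sylow $2$-subgroup of $N/Z$. As we are not in
Cases 1 or 2, $H_h\ne H$, so $\psi_h=\Ind_{H_h}^H\triv$ lies in $I$. If $h$ fixes a coset
$xH_h$, then $x^{-1}Zx\subset H_h$, which forces $x\in N$. The set $N/H_h$ has odd size,
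and $h$ acts on it with $2$-power order. Thus $\psi_h(h)$ is odd.

The group $I$ is closed under multiplication, since a product of $H$-sets without fixed
points has no fixed points. Expanding the identity
$\prod_{h\in H}\bigl(\psi_h(h)\triv-\psi_h\bigr)=0$ therefore shows that $I$ contains an odd
multiple of $\triv$. Hence $\triv\in J(H)$.
\end{proof}

\section{Local formulae from isogenies}\label{sec:isog}

For a $\sqrt p$-isogeny $\phi$ over a local field $\cK$, put
$$
  \lambda(\phi/\cK)=\mu(\phi/\cK)\cdot(-1)^{\ord_pz(\phi/\cK)} .
$$
Here $\mu=1$ for odd $p$, and for $p=2$ it is the sign of Definition \ref{def:mu} below.
This section is devoted to the following result.

\begin{theorem}\label{thm:isog}
Let $\phi:A\to A'$ be a $\sqrt p$-isogeny over a number field $K$. Then
$\lambda(\phi/K_v)=1$ at finite places $v\nmid p$ of good reduction, and
$$
  (-1)^{\rk_pA}=\prod_{v\textup{ place of }K}\lambda(\phi/K_v).
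$$
\end{theorem}

The point of the construction of $\mu$ is this. The formula in Theorem \ref{thm:facts}(4)
is already a sum over places, but its terms involve the global choice of $\epsilon$. For
the theta class of $A\times A'$ we can write down $\epsilon$ once and for all, on a matrix
group.

\subsection{A universal cochain}

\begin{notation}\label{not:gamma}
Let $\Gamma\subset\GSp_{2n}(\Z_2)$ be the group of symplectic similitudes
$\sigma=\left(\begin{smallmatrix}\alpha&\beta\\2\gamma&\delta\end{smallmatrix}\right)$,
where $\alpha,\beta,\gamma,\delta$ are $n\times n$ matrices over $\Z_2$. Let $W$ and $W'$
be $\F_2^n$, with $\sigma$ acting by $\alpha$ and by $\delta$ respectively. Since
$\alpha^t\delta\equiv1\bmod 2$, the dot product $W\times W'\to\F_2$ is invariant. Let $U$
and $U'$ be the group $W\oplus W'$, with $\sigma$ acting by
$\left(\begin{smallmatrix}\alpha&\beta\\0&\delta\end{smallmatrix}\right)$ and by
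$\left(\begin{smallmatrix}\alpha&0\\\gamma&\delta\end{smallmatrix}\right)$ respectively.
These two extensions are described by the $1$-cocycles
$$
  b_\sigma=\beta\delta^{-1}\in\Hom(W',W),\qquad b'_\sigma=\gamma\alpha^{-1}\in\Hom(W,W'),
$$
in the sense that, for cochains $x$ and $y$ with values in $W$ and $W'$,
\begin{equation}\label{eq:d}
  d(x,y)=(dx+b\cup y,\;dy)\ \text{ in }U,\qquad
  d(x,y)=(dx,\;dy+b'\cup x)\ \text{ in }U'.
\end{equation}
The matrices $b_\sigma$ and $b'_\sigma$ are symmetric, because $\sigma$ is a symplectic
similitude. For matrices over $\F_2$, with $S$ and $S'$ symmetric, off-diagonal terms
cancel in pairs to give
\begin{equation}\label{eq:diag}
  Sy\cdot y=\diag S\cdot y,\qquad \diag(NSN^t)=N\diag S,\qquad
  \tr(SS')=\diag S\cdot\diag S' .
\end{equation}
By the second identity, $c=\diag b$ and $c'=\diag b'$ are $1$-cocycles with values in $W$
and $W'$.

For $N\in\End(W)$ put $Q(N)=\tr(\tilde N^2)\in\Z/4$, where $\tilde N$ is any lift of $N$
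modulo $4$. This is independent of the lift and invariant under conjugation, and
$$
  Q(N+N')=Q(N)+Q(N')+2\tr(NN'),\qquad Q(N)\equiv\tr N \bmod 2 .
$$
Finally, define $\ell:\Gamma\to\{0,1\}\subset\Z/4$ and $\eta:\Gamma^2\to\F_2$ by
$$
  \det\alpha_\sigma\equiv(-1)^{\ell(\sigma)}\bmod 4,\qquad
  \eta(\sigma,\tau)=c_\sigma\cdot b'_{\sigma\tau}(\sigma c_\tau).
$$
\end{notation}

\begin{lemma}\label{lem:eps}
The $\Z/4$-valued $2$-cochain $Q(b\cup b')-d\ell$ takes even values, and
$$
  \epsilon=\tfrac12\bigl(Q(b\cup b')-d\ell\bigr)+\eta\ \in C^2(\Gamma,\F_2)
  \qquad\text{satisfies}\qquad
  d\epsilon=b\cup c'\cup c'+b'\cup c\cup c .
$$
\end{lemma}

\begin{proof}
Fix $\sigma,\tau,\upsilon\in\Gamma$. Write $b_1,b_2,b_3$ for $b_\sigma$,
${}^\sigma b_\tau$, ${}^{\sigma\tau}b_\upsilon$, and similarly for $b'$, $c$ and $c'$. We have
$$
  \alpha_{\sigma\tau}=\alpha_\sigma\alpha_\tau+2\beta_\sigma\gamma_\tau
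  \equiv(1+2b_1b_2')\,\alpha_\sigma\alpha_\tau \pmod 4 .
$$
Taking determinants gives $d\ell(\sigma,\tau)\equiv\tr(b_1b_2')\equiv Q(b_1b_2')\bmod 2$,
which is the first claim.

The values of $Q(b\cup b')$ and $\eta$ at $(\sigma,\tau)$ are $Q(b_1b_2')$ and
$c_1\cdot(b_1'+b_2')c_2$. Both expressions are $\Gamma$-invariant. So, by the cocycle
relations and \eqref{eq:diag}, their coboundaries at $(\sigma,\tau,\upsilon)$ are
\begin{align*}
  d\,Q(b\cup b')
   &=Q(b_2b_3')-Q(b_1b_3'+b_2b_3')+Q(b_1b_2'+b_1b_3')-Q(b_1b_2')\\
   &=2\tr\bigl((b_1b_2'b_1)\,b_3'\bigr)+2\tr\bigl(b_1\,(b_3'b_2b_3')\bigr)\\
   &=2\,\bigl(b_1c_2'\cdot c_3'+c_1\cdot b_3'c_2\bigr),\\[2pt]
  d\eta
   &=c_2\cdot(b_2'+b_3')c_3+(c_1+c_2)\cdot(b_1'+b_2'+b_3')c_3\\
   &\qquad+c_1\cdot(b_1'+b_2'+b_3')(c_2+c_3)+c_1\cdot(b_1'+b_2')c_2\\
   &=b_1'c_2\cdot c_3+c_1\cdot b_3'c_2 .
\end{align*}
Hence $d\epsilon=b_1c_2'\cdot c_3'+b_1'c_2\cdot c_3$, as required.
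\end{proof}

\subsection{The local invariant $\mu(\phi/\cK)$}

Let $\phi:A\to A'$ be a $\sqrt2$-isogeny over a field $L$, and let $n=\dim A$. A
\emph{frame} is a basis $e_1,\dots,e_n,f_1,\dots,f_n$ of the Tate module $T_2A$ that is
symplectic for some generator of $\Z_2(1)$, and in which the $e_i$ span $\ker\phi$
modulo~$2$. Frames exist because $\ker\phi$ is a Lagrangian, and any two differ by an
element of $\Gamma$. The vectors $\frac12\phi(e_i),\phi(f_i)$ form a symplectic basis of
$T_2A'$. So a frame gives a homomorphism $\rho:\Gal(\overline L/L)\to\Gamma$ and
identifications $A[2]=U$, $A'[2]=U'$. We pull back $b,b',c,c'$ and $\epsilon$ along $\rho$.

Put $B=A\times A'$, and define $\pi\in\End(B)$ by $\pi(a,a')=(\phi^\vee a',\phi a)$. Then
$\pi$ is self-dual and $\pi^2=2$. On $B[2]=U\oplus U'$ it is given by
$$
  \pi(x,y;\,x',y')=(x',0;\,0,y).
$$
So $B[\pi]=\{(x,0;0,y)\}=W\oplus W'$. The Weil pairing of $\pi$ on this group is
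$x_1\cdot y_2+y_1\cdot x_2$, and we write $\cup_\pi$ for the associated cup product. It is
related to the one on $B[2]$ by
\begin{equation}\label{eq:cup}
  u\cup w=\pi u\cup_\pi w\qquad\text{for cochains $u$ in $B[2]$ and $w$ in $B[\pi]$.}
\end{equation}

The form $q(x,y)=x\cdot y$ refines the Weil pairing on both $U$ and $U'$. By
\eqref{eq:diag}, the form $\sigma q-q$ is $b_\sigma y\cdot y=c_\sigma\cdot y$ on $U$, and
$x\cdot b'_\sigma x=x\cdot c'_\sigma$ on $U'$. So the theta class of $B$ is represented by
the $B[\pi]$-valued cocycle
$$
  \theta=(c,0;\,0,c').
$$

\begin{definition}\label{def:mu}
Let $L=\cK$ be a local field. By Theorem \ref{thm:facts}(5) and the surjectivity of $\pi$,
there is a point $P\in B(\overline\cK)$ with $d(\pi P)=\theta$. Then $2\,dP=\pi\theta=0$,
so
$$
  dP=(t,c';\,c,t')
$$
for some $1$-cochains $t$ and $t'$ with values in $W$ and $W'$. As $dP$ is a cocycle,
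\eqref{eq:d} gives $dt=b\cup c'$ and $dt'=b'\cup c$. By Lemma \ref{lem:eps},
$$
  \xi=t\cup c'+t'\cup c+\epsilon
$$
is therefore a $2$-cocycle. We set $\mu(\phi/\cK)=1$ if its class in
$H^2(\cK,\F_2)=\Br(\cK)[2]$ is trivial, and $\mu(\phi/\cK)=-1$ otherwise.
\end{definition}

\begin{lemma}\label{lem:mu}
The sign $\mu(\phi/\cK)$ is independent of $P$ and of the frame. It is $1$ if $\cK$ is
non-archimedean of odd residue characteristic and $A$ has good reduction.
\end{lemma}

\begin{proof}
Any other choice of point is $P+R$ with $\pi R\in B(\cK)$, and this changes $\xi$ by
$dR\cup_\pi\theta$. Both $dR$ and $\theta=d(\pi P)$ lie in the Kummer image for $\pi$, so
their cup product is trivial by Theorem \ref{thm:facts}(2).

For the frame, consider the group
$\tilde\Gamma=\{(u,\sigma)\in(U\oplus U')\rtimes\Gamma:\pi u=\theta_\sigma\}$, which
surjects onto $\Gamma$. Reading $t$ and $t'$ as the outer coordinates of $u$, the formula
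for $\xi$ defines a $2$-cocycle on $\tilde\Gamma$. Our $\xi$ is its pullback along the
homomorphism $(dP,\rho)$. Conjugating this homomorphism by $(u,\sigma)\in\tilde\Gamma$
amounts to changing the frame by $\sigma$ and translating $P$ by the $2$-torsion point $u$.
Inner automorphisms act trivially on $H^2(\tilde\Gamma,\F_2)$, so the class of $\xi$ does
not change.

In the last case of the lemma, $\rho$ is unramified, and so is $dP$ because
$2P\in B(\cK)$. Thus $\xi$ is inflated from $\hat\Z$, and $H^2(\hat\Z,\F_2)=0$.
\end{proof}

\begin{proposition}\label{prop:sha}
For a $\sqrt p$-isogeny $\phi:A\to A'$ over a number field $K$,
$$
  \prod_v\mu(\phi/K_v)=(-1)^{\ord_p(\#\Sha_p(A)\cdot\#\Sha_p(A'))}.
$$
\end{proposition}

\begin{proof}
For odd $p$ both sides are $1$, by Theorem \ref{thm:facts}(3). Let $p=2$. Choose a frame
over $K$ and use it at every place. Let $P_v$, $t_v$, $t_v'$ and $\xi_v$ be as in
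Definition \ref{def:mu}.

The cochain $u=(0,c';\,c,0)$ has $\pi u=\theta$. Choose $\tilde\theta\in C^1(K,B[4])$ with
$\pi\tilde\theta=u$, and points $R_v$ with $\pi R_v=P_v$. Then $2\tilde\theta=\theta$ and
$d(2R_v)=\theta$. By \eqref{eq:d} we have $du=(b\cup c',0;\,0,b'\cup c)$, and clearly
$u-dP_v=(t_v,0;\,0,t_v')$. So \eqref{eq:cup} gives
\begin{align*}
  d\tilde\theta\cup\theta&=du\cup_\pi\theta=b\cup c'\cup c'+b'\cup c\cup c=d\epsilon,\\
  (\tilde\theta-dR_v)\cup\theta-\epsilon&=(u-dP_v)\cup_\pi\theta-\epsilon=\xi_v .
\end{align*}
By Theorem \ref{thm:facts}(4), the image $a\in\Sha(B)$ of $\theta$ has
$\langle a,a\rangle=\sum_v\inv_v\xi_v$. Now apply Theorem \ref{thm:facts}(5) to
$B=A\times A'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:isog}}

The first claim follows from Theorem \ref{thm:facts}(2) and Lemma \ref{lem:mu}.

Let $D$ and $D'$ be the maximal divisible subgroups of $\Sha(A)[p^\infty]$ and
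$\Sha(A')[p^\infty]$. The maps $\phi:D\to D'$ and $\phi^\vee:D'\to D$ are surjective, since
both composites are $[p]$. So $\#\Sha(A)[\phi]=\#D[\phi]\cdot\#\Sha_p(A)[\phi]$, and
similarly for $\phi^\vee$. By Theorem \ref{thm:facts}(3), $\Sha_p(A')[\phi^\vee]$ is dual to
the cokernel of $\phi:\Sha_p(A)\to\Sha_p(A')$. Theorem \ref{thm:facts}(2) thus becomes
$$
  \prod_vz(\phi/K_v)=\frac{z(\phi/K)}{z(\phi^\vee/K)}\cdot
  \frac{\#D[\phi]}{\#D'[\phi^\vee]}\cdot\frac{\#\Sha_p(A)}{\#\Sha_p(A')} .
$$
Modulo squares we may replace each quotient by a product. We have
$$
  z(\phi/K)\,z(\phi^\vee/K)=z([p]/K)=p^{\rk A},\qquad
  \#D[\phi]\cdot\#D'[\phi^\vee]=\#D[p]=p^{\rk_pA-\rk A}.
$$
Taking $\ord_p$ and applying Proposition \ref{prop:sha} completes the proof. \qed

\section{Parity of ranks of Jacobians}\label{sec:main}

We now combine the previous two sections. For each $g\ge1$ fix, once and for all, lattices
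$M_p$ and $p$-Lagrangians $C_p$ for $G=\Sp_{2g}(\F_2)$ as in Theorem \ref{thm:lattices}.

\subsection{The local signs}

Let $A/L$ have dimension $g$. A symplectic isomorphism $A[2]\simeq V$ gives a homomorphism
$\Gal(\overline L/L)\to G$, and so a Galois action on every $G$-lattice $M=\Z^k$. Let
$A\otimes M$ be the corresponding twist of $A^k$. Its group of $\overline L$-points is
$A(\overline L)\otimes M$, with the diagonal Galois action. Signed permutations preserve the
product polarisation, so $A\otimes M$ is principally polarised. Its Weil pairing on
$A[p]\otimes M$ is the tensor product of the Weil pairing of $A$ and the dot product.

It follows that $(A\otimes M_p)[p]$ contains a Galois-stable Lagrangian, namely
$A[p]\otimes C_p$ for odd $p$, and $C_2\subset V\otimes M_2=A[2]\otimes M_2$ for $p=2$. By
Theorem \ref{thm:facts}(1) it is the kernel of a $\sqrt p$-isogeny $\phi_{A,p}$ from
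$A\otimes M_p$.

If the isomorphism $A[2]\simeq V$ is changed by $s\in G$, then $1\otimes s$ identifies the
old twist with the new one, respecting the polarisations and the Lagrangians. So, up to
isomorphism, $\phi_{A,p}$ depends only on $A/L$. Its construction commutes with extension of
the base field.

\begin{definition}
For a principally polarised abelian variety $A$ of dimension $g$ over a local field $\cK$,
let
$$
  \wa(A/\cK)=\prod_{p\,\mid\,\#\Sp_{2g}(\F_2)}\lambda(\phi_{A,p}/\cK),
$$
the product being empty if $g=0$. For a curve $X/\cK$ let $\wa(X/\cK)=\wa(\Jac_X/\cK)$,
using the canonical principal polarisation. As in \cite{DGKM}, the curve need not be
geometrically connected.
\end{definition}

\subsection{The parity formula}

\begin{theorem}\label{thm:main}
Let $A$ be a principally polarised abelian variety of dimension $g$ over a number field
$K$, and let $F=K(A[2])$. Then $\wa(A/K_v)=1$ for almost all $v$. If $\Sha(A/F)[p^\infty]$
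is finite for each prime $p\mid\#\Sp_{2g}(\F_2)$, then
$$
  (-1)^{\rk A}=\prod_{v\textup{ place of }K}\wa(A/K_v).
$$
\end{theorem}

\begin{proof}
We may assume that $g\ge1$. Theorem \ref{thm:isog} gives the first claim, and shows that
$$
  \prod_v\wa(A/K_v)=\prod_p(-1)^{\rk_p(A\otimes M_p)} .
$$
Over $F$, the variety $A\otimes M_p$ is a power of $A$. The kernel of restriction from $K$
to $F$ on its Tate--Shafarevich group is killed by $[F:K]$, hence finite. So
$\Sha(A\otimes M_p)[p^\infty]$ is finite, and $\rk_p(A\otimes M_p)=\rk(A\otimes M_p)$.

For a $\Q[G]$-module $M$, the integer $\dim_\Q(A(F)\otimes M)^{\Gal(F/K)}$ is additive in
$M$, so it defines a homomorphism $R(G)\to\Z$. This sends $\chi_{M_p}$ to
$\rk(A\otimes M_p)$ and $\triv$ to $\rk A$. By Theorem \ref{thm:lattices},
$\sum_p\rk(A\otimes M_p)\equiv\rk A\pmod 2$.
\end{proof}

\begin{corollary}\label{cor:jac}
Let $K$ be a number field over which all Jacobians have finite Tate--Shafarevich group.
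Then $(-1)^{\rk\Jac_X}=\prod_v\wa(X/K_v)$ for every curve $X/K$.
\end{corollary}

\begin{proof}
Let $A=\Jac_X$ and $F=K(A[2])$. By Shapiro's lemma, $\Sha(A/F)$ is the Tate--Shafarevich
group of $\Res_{F/K}A$ over $K$. Like any abelian variety over an infinite field,
$\Res_{F/K}A$ is a quotient of a Jacobian \cite[Theorem 10.1]{MilJV}, and hence an isogeny
factor of one. So $\Sha(A/F)$ is finite, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
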